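\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\operatorname{M}}
\newcommand{\ch}{\operatorname{q}}
\newcommand{\di}{\operatorname{d}}
\newcommand{\per}{\operatorname{per}}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cA}{\mathcal A}
\newcommand{\bV}{\mathbf V}
\newcommand{\ve}{\varepsilon}

\begin{document}

\title{Coulomb's law for lozenge tilings with a positive density of holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider lozenge tilings containing any number of mobile triangular holes of a fixed even side $k\ge4$, each of weight $z$. We prove that for small $z>0$ these holes have positive density and yet do not screen. Two distant test holes of side two still interact by Coulomb's law, with the exponent multiplied by a constant $\kappa(z)<1$. For $k\ge6$ we prove the superposition principle for any neutral collection of such test holes. The gas of holes is thus in a Kosterlitz--Thouless phase. The proof is a convergent renormalization group analysis, and includes a short argument for the existence of the required curve of fixed points.
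\end{abstract}

\maketitle

\section{Introduction}

A hole in a lozenge tiling behaves like an electrical charge. Let $\ch(O)$ be the number of up-pointing unit triangles of the hole $O$ minus the number of down-pointing ones. Ciucu \cite{sc} discovered that the correlation of distant holes, which measures the number of tilings of their complement, obeys the two dimensional Coulomb law
\begin{equation}\label{coulomb}
\omega(O_1,\dots,O_r)\sim C\prod_{i<j}\di(O_i,O_j)^{\frac12\ch(O_i)\ch(O_j)},
\end{equation}
where $\di$ is the Euclidean distance. He proved this for triangles of even side \cite{ec} and conjectured it for all holes \cite{ov}. The case of monomers on the square lattice goes back to Fisher and Stephenson \cite{FS} and was settled by Dub\'edat \cite{Dub}. The hexagons with a core and three satellites of Ciucu and Fischer \cite{CF} were devised to test \eqref{coulomb} on non-collinear holes of odd side.

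All this work concerns finitely many pinned holes, that is, charges in a vacuum. This paper considers charges in matter. We let the tiling contain, besides lozenges, any number of triangles of side $k$ of either orientation, and we ask what becomes of \eqref{coulomb}.

The heuristic of Kosterlitz and Thouless \cite{KT} predicts the answer. By \eqref{coulomb}, an isolated hole in a region of size $R$ costs a factor $R^{-k^2/4}$, and it has about $R^2$ possible positions. For $k\le2$ free holes should therefore appear and screen every charge. For $k=1$ this is the monomer-dimer model, whose correlations indeed decay exponentially \cite{HL,vdB}; see \cite{KM} for simulations of the screening. For $k\ge3$ rare holes should bind into dipoles, and \eqref{coulomb} should survive with a dielectric constant. We prove this for all even $k\geq4$ and test holes of side two.

For the Coulomb gas itself the dipole phase was established by Fr\"ohlich and Spencer \cite{FrSp}; see also Falco \cite{Fal}. Their proofs start from an exact Gaussian representation, which tilings do not have. The closest results on tilings are those on weakly interacting dimers by Giuliani, Mastropietro and Toninelli \cite{GMT}, continued in \cite{GRT,GMRT}. There the perturbation conserves charge, so there are no holes, and the observables are dimers and heights. We know of no earlier proof of Coulomb's law in a tiling with a positive density of mobile charged holes.

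Like these authors we use a fermionic renormalization group. We set it up as the iteration of one analytic map on a Banach space, in the spirit of \cite{GMR}. The main difficulty is that the dipoles generate an interaction which neither grows nor decays to first order. For Luttinger liquids its flow was controlled in \cite{BGPS} using the exact solution of Mattis and Lieb \cite{ML}, and in \cite{BM} using Ward identities. Section~\ref{fixsec} gives a short direct argument. It is also based on the chiral symmetries, and it borrows the notion of a redundant operator from \cite{Weg,IIS}.

\section{Statement of main results}

Fix an even integer $k\ge4$. Let $T_N$ be the torus made from a lattice rhombus of side $N$. For a region $U\subset T_N$, consider the tilings of $U$ by lozenges\footnote{A lozenge consists of two unit triangles sharing a side. We draw one family of lattice lines horizontally.} and by lattice triangles of side $k$, which we call {\it mobile holes}. Let $\M_z(U)$ be the sum, over these tilings, of $z$ to the number of mobile holes. For disjoint holes $O_1,\dots,O_r$ set
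\begin{equation}\label{defomega}
\omega_z(O_1,\dots,O_r):=\lim_{N\to\infty,\ 3\nmid N}
\frac{\M_z(T_N\setminus(O_1\cup\dots\cup O_r))}{\M_z(T_N)}.
\end{equation}
For $z=0$ and total charge zero this is the correlation of \cite{ec}, denoted $\widetilde\omega$ in \cite{CF}.

\begin{theo}\label{main}
There exist $z_0>0$ and analytic functions $\kappa(z)$ and $A(z)$, positive on $[0,z_0]$, with $\kappa(0)=1$ and $A(0)=\sqrt3/(2\pi)$, such that the following holds for $0\le z\le z_0$.

$(a)$ The limit \eqref{defomega} exists whenever the $O_i$ are lozenges or triangles of even side. In particular, the weighted tilings of $T_N$, $3\nmid N$, converge to a random tiling of the plane. In it, each triangle of side $k$ is a mobile hole with probability at least $cz^2$, where $c>0$.

$(b)$ If $O_1$ and $O_2$ are triangles of side two of opposite orientations, then
\begin{equation}\label{two}
\omega_z(O_1,O_2)\sim A(z)^2\,\di(O_1,O_2)^{-2\kappa(z)},\qquad \di(O_1,O_2)\to\infty.
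\end{equation}

$(c)$ Let $k\ge6$, and let $y_1,\dots,y_r$ be distinct points of the plane. If $O_1,\dots,O_r$ are triangles of side two with total charge zero, and $O_i$ stays within bounded distance of $Ry_i$, then
\begin{equation}\label{many}
\omega_z(O_1,\dots,O_r)\sim A(z)^r\prod_{i<j}\di(O_i,O_j)^{\frac12\kappa(z)\ch(O_i)\ch(O_j)},\qquad R\to\infty.
\end{equation}
\end{theo}

The constant $1/\kappa(z)$ is the dielectric constant of the gas of holes. Our second result shows that it exceeds its value in the vacuum.

\begin{theo}\label{strict}
We have $\kappa(z)=1-c_kz^2+O(z^4)$ with $c_k>0$.
\end{theo}

\begin{rem}
For $k=4$ a test hole can reverse its charge by capturing a mobile hole. The right hand side of \eqref{many} is then replaced by a sum of Coulomb products, one for each neutral choice of signs; see \eqref{general}.
\end{rem}

The proof of Theorem \ref{main} has four steps.
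\begin{enumerate}
\item We write $\M_z$ as a Grassmann integral (Section \ref{grsec}).
\item We integrate one length scale at a time (Sections \ref{onesec} and \ref{mapsec}), and show that the result converges to a point on a curve of fixed points (Section \ref{fixsec}).
\item We show that correlations at large distances depend, up to constant factors, only on this point (Section \ref{corsec}).
\item We compute them on a solvable model (Section \ref{lutsec}).
\end{enumerate}

\section{A Grassmann integral for $\M_z$}\label{grsec}

We identify unit triangles with their centers, and write $\Lambda$ for the lattice of translations and $|\Lambda|$ for the area of its cell. Enlarge the hexagonal dual graph by a horizontal {\it chord} between any two consecutive unit triangles of the same orientation in a row. Each hexagonal face is cut by two chords into two triangles and a quadrilateral. Orient the old edges away from the up-pointing unit triangles. Orient the chords so that the triangular faces have an odd number of clockwise edges. The quadrilaterals then do too, so this is a translation invariant Kasteleyn orientation.

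Attach a Grassmann variable $\psi^+(x)$ to each up-pointing unit triangle and $\psi^-(x)$ to each down-pointing one. If a hole $O$ is a disjoint union of edges of the enlarged graph, let $m_O$ be the product of $\psi(\text{tail})\psi(\text{head})$ over these edges. For a triangle of even side we use chords along its horizontal side and vertical lozenges elsewhere. The rotation by $120^\circ$ about the center of such a triangle is an even permutation of its unit triangles. Its monomial is therefore covariant under these rotations, as well as under translations.

For each of the four choices $\theta$ of periodic or antiperiodic boundary conditions on $T_N$, let $\langle\cdot\rangle_\theta$ be the normalized Grassmann integral with weight
\begin{equation}\label{weight}
\exp\Big(\sum_{x\sim y}\psi^+(x)\psi^-(y)+z\sum_Hm_H\Big),
\end{equation}
where $H$ runs over the triangles of side $k$.

\begin{lem}\label{kast}
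Let $z\ge0$, and suppose the four normalizing integrals are non-zero. Then the ratio in \eqref{defomega} equals $\sum_\theta w_\theta\langle m_{O_1}\cdots m_{O_r}\rangle_\theta$, where $\sum_\theta w_\theta=1$ and $|w_\theta|\le1/2$.
\end{lem}

\begin{proof}
Expand the unnormalized integral of $m_{O_1}\cdots m_{O_r}$. Each tiling appears with its weight, times the Pfaffian sign of the corresponding perfect matching of the enlarged graph. By Kasteleyn's theorem for the torus (see \cite{CR}), there are constants $c_\theta=\pm1/2$ for which the $c_\theta$-combination of the four signs is $1$ for every matching. Hence $w_\theta=c_\theta Z_\theta/\M_z(T_N)$, where $Z_\theta$ is the normalizing integral. As $Z_\theta$ is a signed count of the tilings, $|Z_\theta|\le\M_z(T_N)$.
\end{proof}

It is therefore enough to show that the four expectations have a common limit, and to study it. From now on $z$ may be complex.

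The quadratic part of \eqref{weight} has symbol $\cK(p)=|\Lambda|^{-1}\sum_\delta e^{-ip\cdot\delta}$, where $\delta$ runs over the vectors from an up-pointing unit triangle to its three neighbors. Modulo the dual lattice, $\cK$ has two zeros $K_1$ and $K_2=-K_1$, both of order three in the quotient group. With suitable labels,
\begin{equation}\label{zeros}
\cK(K_j+p)=c_j\big(D_j(p)+f_j(p)\big),\qquad D_1=p_1+ip_2,\quad D_2=p_1-ip_2,
\end{equation}
where $f_j=O(|p|^2)$ and $c_2=-\overline{c_1}\ne0$. If $3\nmid N$, the allowed momenta stay at distance at least $c/N$ from the zeros, for every $\theta$.

\section{Integration of one scale}\label{onesec}

\subsection{Notation}
We work with four Grassmann fields $\psi^\sigma_j(x)$, where $\sigma=\pm$, $x\in\mathbb R^2$, and $j=1,2$ is the {\it species}. The {\it charge} of a monomial is the sum of its $\sigma$'s. A symbol is a pair $G=(G_1,G_2)$ of functions of $p$, and its kernel is $g_j(x)=\int e^{ip\cdot x}G_j(p)\,d^2p/(2\pi)^2$.

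Let $\mu_G$ be the Gaussian integration whose only contractions are $\langle\psi^+_j(x)\psi^-_j(y)\rangle=g_j(x-y)$. Let $\Delta_G$ perform one contraction in all possible ways, so that $e^{\Delta_G}$ is convolution with $\mu_G$. Put $Q_f=\sum_j\int(f_j(-i\nabla)\psi_j^+)\psi^-_j$. We have
\begin{equation}\label{rules}
\mu_{G+G'}=\mu_G*\mu_{G'},\qquad e^{Q_f}\mu_G=\mathrm{const}\cdot\mu_{G/(1+fG)}.
\end{equation}

A {\it functional} is a series $F=\sum_{m\text{ even}}\int F_m(\xi_1,\dots,\xi_m)\psi(\xi_1)\cdots\psi(\xi_m)$ with antisymmetric kernels, where $\xi=(x,\sigma,j)$. For a finite set of points let $t$ be the length of a shortest network connecting it, and let $w=e^{\sqrt t}$. A {\it bulk} functional has no constant term, and has the norm
\[
\|F\|_{h,s}=\sum_{m\ge2}h^m\sup_{\xi_1}\int w(x_1,\dots,x_m)^s|F_m|\,d\xi_2\cdots d\xi_m .
\]
A functional {\it anchored} at a finite set $X$ has the norm
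\[
\|F\|_{h,s}=\sum_{m\ge0}h^m\int w(X\cup\{x_1,\dots,x_m\})^s|F_m|\,d\xi_1\cdots d\xi_m .
\]

A {\it torus of size} $\ell\ge1$ is $\mathbb R^2/\ell\Lambda$, with fields that are periodic up to phases, opposite for $\sigma=\pm$. We always assume that the allowed momenta stay at distance at least $c/\ell$ from $0$. On a torus, integrals over $p$ become Riemann sums and the norms use the distance of the torus. Summing a kernel over the periods, with the phases, defines the periodization $\per F$ of an anchored or periodic bulk functional. It does not increase the norms.

\subsection{Truncated expectations}
Let $E^T(F_1,\dots,F_r)$ be the coefficient of $s_1\cdots s_r$ in $\log e^{\Delta_G}e^{\sum s_iF_i}$. If some $F_i$ are anchored, we anchor it at the union of their anchors. Otherwise we discard its constant term.

\begin{lem}\label{tree}
Suppose that $\int|G_j|\,d^2p/(2\pi)^2\le\gamma^2$, and that $\alpha$ bounds the supremum and the integral of $e^{\sqrt{|x|}}|g_j(x)|$. Let $h'=8(h+\gamma)$, $h\ge1$.

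$(a)$ In the plane and on a torus, $\|E^T(F_1,\dots,F_r)\|_{h,1}\le r!\,\alpha^{r-1}\prod_i\|F_i\|_{h',1}$.

$(b)$ Suppose also that $g(x)=O(e^{-2\sqrt{|x|}})$, that the hypothesis on $\gamma$ holds on a torus $\mathbb T$ of size $\ell$, and that the set of anchors has diameter at most $\ell/4$. Then
\[
\|E^T_{\mathbb T}(\per F_1,\dots,\per F_r)-\per E^T(F_1,\dots,F_r)\|_{h,1/2}\le r!\,C_G^{\,r}\,e^{-c\sqrt\ell}\prod_i\|F_i\|_{h',1}.
\]
The same holds for fields on a lattice, with sums in place of integrals.
\end{lem}

\begin{proof}
We use the standard tree formula \cite{Les,SW,GM}:
\[
E^T(F_1,\dots,F_r)=\sum_T\int d\pi_T(\tau)\,
e^{\sum_{a,b}\tau_{ab}\Delta^{ab}}\prod_{\{a,b\}\in T}(\Delta^{ab}+\Delta^{ba})\,F_1\cdots F_r .
\]
Here $T$ runs over the trees on $\{1,\dots,r\}$, $\pi_T$ is a probability measure on positive semidefinite matrices with unit diagonal, and $\Delta^{ab}$ contracts a $\psi^+$ of $F_a$ with a $\psi^-$ of $F_b$. When the exponential contracts a given set of $2n$ fields it produces a Gram determinant, of modulus at most $\gamma^{2n}$.

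Take the terms with $m_a$ fields at the vertex $a$. By Cayley's formula for trees with given degrees, the number of ways to choose $T$ and the fields on its lines is at most $r!\prod4^{m_a}$. Each other field is external or enters the determinant, which gives at most $\prod(h+\gamma)^{m_a}$. Since $\sqrt t$ is subadditive, the weight of the result is at most the product of the weights of the vertices and tree lines.

If there is no anchor, integrate along the tree towards the pinned external field. Otherwise, first bound by their suprema enough lines to leave one anchored vertex in each component, and integrate towards these vertices. This proves $(a)$, with a factor $\prod 2^{m_a}$ to spare.

For $(b)$, write the tree lines and the vertices on the torus as sums over periods. This unfolds each term to the plane, the anchored vertices being possibly moved by periods. Call a term {\it long} if the total length of its vertices and tree lines exceeds $\ell/4$. As only half of the weight is used by the norm on the left, the long terms on either side gain a factor $e^{-\sqrt\ell/4}$.

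The other terms are the same on both sides, except that one determinant is formed from $g$ and the other from its periodization. Their entries differ by $O(e^{-c\sqrt\ell})$. Interpolating linearly between the two preserves the Gram bound. So the difference of the determinants gains $O((\sum m_a)^2e^{-c\sqrt\ell})$, and the spare factor absorbs $(\sum m_a)^2$.
\end{proof}

\subsection{Power counting}
Fix a radial function $0\le\chi\le1$ of Gevrey class $3/2$, equal to $1$ for $|p|\le1$ and to $0$ for $|p|\ge2$. Compactly supported symbols of this class have kernels that are $O(e^{-c|x|^{2/3}})$. Let $\gamma$ be an absolute constant such that the hypothesis on $\gamma$ holds, in the plane and on all tori, for symbols supported in $|p|\le2$ and bounded by $10/|p|$. Put $h=8(1+\gamma)$ and
\[
\|\cdot\|_-=\|\cdot\|_{1,1/2},\qquad\|\cdot\|=\|\cdot\|_{h,1},\qquad\|\cdot\|_+=\|\cdot\|_{2h,2}.
\]

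Let $\varphi$ be the {\it smoothing} which multiplies the Fourier transform of each field by $\chi(p/3)$. Call a functional {\it null} if it vanishes on fields with momenta in $|p|<3$. Smoothing changes a functional by a null one, and at most multiplies the norm of its $m$th kernel by $C^m$. Put
\[
J_j=\varphi\!\int\!\psi^+_j\psi^-_j,\qquad I=\varphi\!\int\!\psi^+_1\psi^-_1\psi^+_2\psi^-_2,\qquad\Psi^\sigma(x)=\varphi\big(\psi_1^\sigma(x)\psi_2^\sigma(x)\big).
\]
For large $L$, let $\cS$ be the substitution $\psi(x)\to L^{-1/2}\psi(x/L)$ followed by $\varphi$. It moves an anchor $X$ to $X/L$. Note that $\cS\varphi=\cS$, and that $\cS I=I$, $\cS J_j=LJ_j$ and $\cS\Psi^\sigma(x)=L^{-1}\Psi^\sigma(x/L)$.

\begin{lem}\label{power}
The following holds with $C$ independent of $L$, and also with $4h$ in place of $2h$.

$(a)$ For bulk $F$ we have $\|\cS F\|_+\le CL\|F\|_-$. Suppose that $F_2$ and $F_4$ are translation invariant and that the quadratic part of $F$ is $Q_f$. Then there is a unique $\lambda$ for which the quartic kernel of $F-\lambda I$ has integral zero over the positions, and
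\[
\big\|\cS F-\varphi Q_{Lf(0)+p\cdot\nabla f(0)}-\lambda I\big\|_+\le CL^{-1}\|F\|_- .
\]

$(b)$ If $B$ is anchored at $X$ and has no constant term, then $\|\cS B\|_+\le CL^{-1}e^{-\sqrt{\operatorname{diam}X}/4}\|B\|_-$. If moreover $X=\{x\}$ and $B$ has no quadratic terms of charge zero, then $\cS B$ is within $CL^{-2}\|B\|_-$ of the span of $\Psi^\pm(x/L)$.

The first bounds in $(a)$ and $(b)$ also hold on tori.
\end{lem}

\begin{proof}
Scaling multiplies the norm of an $m$th kernel by $L^{2-m/2}$ in the bulk case, and by $L^{-m/2}$ in the anchored case. For $L\ge256$ the weights satisfy $(1+t)^2e^{2\sqrt{t/L}}\le Ce^{\sqrt t/4}$. For large $L$, the factors $(Ch)^m$ due to smoothing and to the change of norm are thus dominated by the powers of $L$. This gives the first bounds, and disposes of $m\ge6$ in $(a)$ and of $m\ge4$ in $(b)$.

In the remaining kernels, expand the smoothed fields by Taylor's formula about the position of the first field, or about the anchor. Each order gains $t/L$. We expand to second order for $m=2$ in $(a)$, and to first order otherwise. By antisymmetry, the only products of undifferentiated fields at one point that can occur are $\psi^+_1\psi^-_1\psi^+_2\psi^-_2$ for $m=4$, and $\psi_1^\sigma\psi_2^\sigma$ in $(b)$.
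\end{proof}

We fix $L$, large compared with the absolute constants. The word {\it small} will mean small depending on $L$ only.

\section{The renormalization map}\label{mapsec}

For small $\ve>0$, consider the bulk functionals that are invariant under the substitutions
\begin{equation}\label{sym}
\psi^\sigma_j\to e^{2\pi i\sigma/k}\psi^\sigma_j,\qquad
\psi_j^\sigma(x)\to e^{i\sigma K_j\cdot v}\psi_j^\sigma(x+\ve v)\ \ (v\in\Lambda),\qquad
\psi^\sigma_j(x)\to b^\sigma_j\psi^\sigma_j(\varrho x).
\end{equation}
Here $\varrho$ is the rotation by $120^\circ$, and the $b_j^\sigma$ are fixed phases for which $Q_D$ is invariant.

Let $F$ be the smoothing of such a functional. The second symmetry says that in each Fourier component of $F_m$, the sum $\sum\sigma_a(K_{j_a}+\ve p_a)$ lies in the dual lattice. For $m\le4$ all $|p_a|\le6$, so this forces $\sum\sigma_ap_a=0$ and puts $\sum\sigma_aK_{j_a}$ in the dual lattice. Hence $F_2$ and $F_4$ are translation invariant. Together with the first symmetry, it follows that the quadratic part of $F$ is some $Q_f$. By the third symmetry, $f_j(\varrho p)/f_j(p)$ is the same non-trivial cube root of unity as for $D_j$. Thus
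\[
f_j=\zeta_jD_j+O(|p|^2)
\]
for some constants $\zeta_j$. This is where $k\ne2$ is used.

Let $\cZ$ be the substitution $\psi_j^\sigma\to(1+\zeta_j)^{-1/2}\psi_j^\sigma$, and put
\[
V=\cZ(F-\varphi Q_{\zeta D}),\qquad G_\zeta=\frac{\chi_\zeta}{D},\qquad\chi_\zeta=\frac{(1+\zeta)\chi}{1+\zeta\chi}.
\]
We call $(\zeta,V)$ the {\it normalization} of $F$. By \eqref{rules}, the substitution $\cZ$ turns $e^F\mu_{G_0}$ into a multiple of $e^V\mu_{G_\zeta}$.

A {\it state} is a pair $\bV=(\zeta,V)$, where $\zeta\in\mathbb C^2$, $V$ has the symmetries \eqref{sym}, $V_2$ and $V_4$ are translation invariant, and the quadratic symbol of $V$ is $O(|p|^2)$. We write $V=\lambda I+Y$ as in Lemma \ref{power}. With the norm $\|\cdot\|$ the states form a Banach space $\cX_\ve$. Let $\cX_0$ consist of the states that are also invariant under all translations and all phase changes $\psi_j^\sigma\to e^{i\sigma\vartheta_j}\psi^\sigma_j$. It is contained in every $\cX_\ve$.

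For a small state define
\[
\Gamma_\zeta=\frac{\chi_\zeta(p)-\chi(Lp)}{D(p)},\qquad
\Phi(V)=\log e^{\Delta_{\Gamma_\zeta}}e^V=\sum_{r\ge1}\frac1{r!}E^T(V,\dots,V),
\]
and let $R\bV$ be the normalization of $\cS\Phi(V)$. On a torus, by \eqref{rules}, this step changes $\int e^Vd\mu_{G_\zeta}$ only by a non-zero factor. An insertion $B$, bulk or anchored, is transformed into
\[
T_{\bV}B:=\cZ\cS\,\Phi'(V)B\qquad\text{(constant term omitted)},
\]
where $\cZ$ is the substitution used in forming $R\bV$.

By Lemmas \ref{tree} and \ref{power}, $R$ maps a small ball of $\cX_\ve$ analytically into $\cX_{\ve/L}$, even with the norm $\|\cdot\|_+$ on the target. The bounds are uniform in $\ve$, and $\cX_0$ is preserved. The operator $T_\bV$ is analytic in $\bV$. Since $\gamma$ does not depend on $L$, the derivative $\Phi'(V)$ has norm at most $2$ from $\|\cdot\|$ to $\|\cdot\|_-$ for small $V$. The higher derivatives are bounded on the same ball.

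Put $y=(\zeta,Y)$. We have $R(\zeta,0)=0$, and $\Delta_{\Gamma_0}I=0$ because $\Gamma_0$ is odd. By Lemma \ref{power}$(a)$, the derivative of $R$ at $0$ sends $Y$ to a functional of norm at most $CL^{-1}\|Y\|$ and to numbers $\zeta$, $\lambda$ of size at most $C\|Y\|$. Giving $\zeta$ a sufficiently small weight in the norm, we get
\begin{equation}\label{linear}
R(\lambda,y)=(\lambda+l(y),\,Ny)+\text{terms of second order},\qquad\|N\|\le1/4,
\end{equation}
with $l$ a bounded linear form.

\section{A curve of fixed points}\label{fixsec}

By \eqref{linear} and the implicit function theorem, there is a unique small $y_*(\lambda)=O(\lambda^2)$, analytic in $\lambda$, such that $\bV_*(\lambda)=(\lambda,y_*(\lambda))\in\cX_0$ satisfies
\[
R\bV_*(\lambda)=(\lambda+\beta(\lambda),\,y_*(\lambda))
\]
for some $\beta(\lambda)=O(\lambda^2)$.

\begin{prop}\label{fixed}
For small $\lambda$ we have $\beta(\lambda)=0$. Every trajectory $\bV_n=R^n\bV_0$ with $\bV_0\in\cX_\ve$ small stays small and satisfies $\|\bV_n-\bV_*(\lambda_\infty)\|\le C2^{-n}\|\bV_0\|$. The number $\lambda_\infty$ is analytic in $\bV_0$, and $|\lambda_\infty-\lambda_0|\le C\|y_0-y_*(\lambda_0)\|$.
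\end{prop}

The idea is that shifting the momenta of one species produces insertions which $T_\bV$ multiplies exactly by $L$. One of these is proportional to $\lambda$, so $\lambda$ cannot move.

\subsection{Shifting the momenta}
Fix a species $j$ and a vector $b\in\mathbb C^2$. Let $\partial$ act on symbols as $b\cdot\nabla_p$ on the $j$th component and as zero on the other. Let $X$ be the derivation which multiplies $\psi_j^\sigma(x)$ by $i\sigma\,b\cdot x$ and annihilates the other species. For $(\zeta,V)\in\cX_0$, it multiplies the kernel $V_m$ by a function of the differences of the positions, bounded by $Cmt$. Put
\begin{equation}\label{Xi}
\Xi(\bV)=XV+e^{-V}\Delta_se^V+\varphi Q_{\partial D},\qquad s=\partial G_\zeta+(\partial D)G_\zeta^2.
\end{equation}
The symbol $s$ is supported in $1\le|p|\le2$, and $e^{-V}\Delta_se^V$ is a polynomial of degree two in $V$. So $\Xi$ is analytic from the norm $\|\cdot\|_+$ to the norm $\|\cdot\|$.

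\begin{lem}\label{noether}
If $\bV\in\cX_0$ is small in the norm $\|\cdot\|_+$, then $T_{R\bV}\big(T_\bV\,\Xi(\bV)-L\,\Xi(R\bV)\big)=0$.
\end{lem}

\begin{proof}
Constant terms are discarded throughout. Expressions containing $e^V$ stand for sums of connected terms. The identities below hold term by term for polynomial $V$, and extend by Lemma \ref{tree}. We may ignore null functionals, since the operations used preserve them and $T$ annihilates them.

Let $E_e$ be the derivation $\psi^\sigma\to e(-i\sigma\nabla)\psi^\sigma$. To a polynomial $P(p,t)=s(p)+2e(p)t-f(p)t^2$ in an indeterminate $t$, with smooth coefficients and $s=0$ for $|p|\geq2$, associate the operator $\hat P=\Delta_s+E_e+Q_f$. One checks on each Fourier mode that
\[
[\Delta_s,Q_f]=-E_{sf},\qquad[\Delta_s,E_e]=2\Delta_{se},\qquad[E_e,Q_f]=2Q_{ef}.
\]
Since $X$ generates translations in $p$, we also have $[X,\hat P]=\widehat{\partial P}$. It follows that
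\begin{align}
e^{\Delta_\Gamma}(X+\hat P)e^{-\Delta_\Gamma}&=X+\hat P_1,& P_1(t)&=P(t+\Gamma)-\partial\Gamma,\label{conj1}\\
e^{-Q_f}(X+\hat P)e^{Q_f}&=X+\hat P_2,& P_2(t)&=(1-ft)^2P\Big(\frac t{1-ft}\Big)-(\partial f)t^2.\label{conj2}
\end{align}

Call $P$ {\it adapted} to $G$ if $P(p,G(p))=\partial G(p)$ for $p\ne0$, and $P=-(\partial D)t^2$ for $|p|\le1$. By \eqref{Xi}, $\Xi(\bV)=e^{-V}(X+\hat P)e^V$ with $P$ adapted to $G_\zeta$. We follow $X+\hat P$ through the definition of $R\bV=(\zeta',V')$.

By \eqref{conj1} with $\Gamma=\Gamma_\zeta$, we get $P_1(G_\zeta-\Gamma)=\partial(G_\zeta-\Gamma)$, and $P_1=P$ for $|p|\le1/L$. Scaling turns $X+\hat P_1$ into $L$ times an operator of the same form, adapted to $G_0$. Next apply \eqref{conj2} with $f=\zeta'D$. We get $P_2(G')=\partial G'$ for $G'=G_0/(1+fG_0)$, and $P_2=-(1+\zeta')(\partial D)t^2$ for $|p|\le1$. Finally $\cZ$ turns $P_2$ into a polynomial adapted to $G_{\zeta'}$.

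Two polynomials adapted to $G_{\zeta'}$ differ by a polynomial $P_0$ that vanishes for $|p|\le1$ and satisfies $P_0(p,G_{\zeta'}(p))=0$. Hence
\[
T_\bV\,\Xi(\bV)-L\,\Xi(R\bV)=Le^{-V'}\hat P_0e^{V'}.
\]
In the next step $\hat P_0$ is conjugated into the operator of $P_0(t+\Gamma_{\zeta'})$. As $\Gamma_{\zeta'}=G_{\zeta'}$ for $|p|\ge1$, this operator is $E_e+Q_f$, with $e$ and $f$ vanishing for $|p|\le1$. Every resulting term has an external field carrying a factor $e$ or $f$, and is annihilated by $\cS$.
\end{proof}

\subsection{Proof of Proposition \ref{fixed}}
Let $T$ act on the bulk functionals that are invariant under translations and phase changes. We have $T_0J_j=LJ_j$. By Lemma \ref{power}$(a)$, $T_0$ has norm at most $C<L/2$ on the quotient by the span of $J_1,J_2$.

Write $\bV=\bV_*(\lambda)$ and $\beta=\beta(\lambda)$. The Riesz projection of $T_\bV$ for the spectrum near $L$ has rank two. It gives a bounded linear map $\pi$ into $\mathbb C^2$ and a $2\times2$ matrix $M$ with
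\[
\pi T_\bV=M\pi,\qquad M=L+O(\lambda),\qquad\pi J_j=e_j+O(\lambda),
\]
where $e_1,e_2$ is the standard basis. As $M$ is invertible, $\pi$ annihilates null functionals.

The states $\bV$ and $R\bV$ differ by $\beta I$. In particular both are $O(\lambda)$ in the norm $\|\cdot\|_+$, and $T_{R\bV}-T_\bV=O(\beta)$. Let $E=T_\bV\Xi(\bV)-L\,\Xi(R\bV)$. By Lemma \ref{noether}, $M\pi E=O(|\beta|\,\|E\|)$, so that
\begin{equation}\label{key}
(M-L)\,\pi\,\Xi(\bV)-L\,\pi\big(\Xi(R\bV)-\Xi(\bV)\big)=O(|\beta|\,\|E\|).
\end{equation}

First take $\partial=\partial/\partial p_1$ on the species $j$. Then $\Xi(\bV)=J_j+O(\lambda)$ and $E=O(1)$. Using \eqref{key} for $j=1,2$ we get $M-L=O(\beta)$.

Now take $\partial=\partial/\partial p_1-i\,\partial/\partial p_2$ on the second species. Then $\partial D=0$, so $\Xi(\bV)$ and $E$ are $O(\lambda)$. Moreover $s_2$ is the radial derivative of $\chi_\zeta$ divided by $|p|$, so its integral is $-2\pi$. Since $XI$ is null,
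\[
\Xi(R\bV)-\Xi(\bV)=-\frac{\beta}{2\pi}J_1+\text{null}+O(\beta\lambda).
\]
Thus \eqref{key} becomes $\beta e_1=O(\beta\lambda)$, and $\beta=0$ for small $\lambda$.

For the second statement put $d_n=\|y_n-y_*(\lambda_n)\|$. Compare $\bV_n$ with the fixed point $\bV_*(\lambda_n)$. By \eqref{linear}, $|\lambda_{n+1}-\lambda_n|\le Cd_n$ and $\|y_{n+1}-y_*(\lambda_n)\|\le d_n/3$. As $y_*'(\lambda)=O(\lambda)$, we get $d_{n+1}\le d_n/2$. The remaining assertions follow, $\lambda_\infty$ being a uniform limit of analytic functions. \hfill$\square$

\section{Correlations}\label{corsec}

\subsection{The infinite volume limit}
A {\it system} consists of a small state $\bV_0$, points $x_1,\dots,x_r$, and for each non-empty $S\subset\{1,\dots,r\}$ a functional $B_S$ anchored at $\{x_i:i\in S\}$. It also includes versions of $V_0$ and the $B_S$ on tori of size $\ell\to\infty$, which differ from the periodizations by $O(e^{-c\sqrt\ell})$ in norm.

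Let $s_i$ be commuting variables with $s_i^2=0$, and let $s_S=\prod_{i\in S}s_i$. On each torus, the {\it correlation} of the system is the coefficient of $s_1\cdots s_r$ in
\[
\int e^{V_0+\sum_Ss_SB_S}\,d\mu_{G_{\zeta_0}}\Big/\int e^{V_0}\,d\mu_{G_{\zeta_0}}.
\]
The {\it truncated correlation} $W_S$ is the coefficient of $s_S$ in the logarithm of this ratio. The correlation is the sum of $W_{S_1}\cdots W_{S_a}$ over the partitions of $\{1,\dots,r\}$.

Split $B_S$ into its constant term $c_{S,0}$ and the rest $B_{S,0}$. Continue by
\begin{equation}\label{rec}
c_{S,n+1}+B_{S,n+1}=\cZ\cS\sum_{\{S_1,\dots,S_a\}}\Phi^{(a)}(V_n)(B_{S_1,n},\dots,B_{S_a,n}),
\end{equation}
where the sum is over the partitions of $S$.

\begin{lem}\label{volume}
For large $\ell$ the denominator above is non-zero, and $W_S\to\sum_{n\ge0}c_{S,n}$ as $\ell\to\infty$. The convergence is uniform for small states and bounded $B_S$, given uniform $O$-constants. The limit is analytic in the state and a bounded polynomial in the $B_{S'}$.
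\end{lem}

\begin{proof}
By Lemma \ref{power}$(b)$, $T_{\bV_n}$ has norm at most $1/4$ on anchored functionals without constant term. By induction on $|S|$ in \eqref{rec}, both $\|B_{S,n}\|$ and $|c_{S,n}|$ are $O(2^{-n})$.

Perform the same steps on the torus, using the numbers $\zeta_n$ computed in the plane. Let $U_n$ be the resulting bulk functional, on a torus of size $\ell_n=\ell L^{-n}$. While $U_n$ is small, Lemmas \ref{tree} and \ref{power} give
\[
\|U_{n+1}-\per V_{n+1}\|\le C_L\big(\|U_n-\per V_n\|+\|V_n\|\,e^{-c\sqrt{\ell_n}}\big).
\]
Since $\sum_{i\ge1}C_L^{\,i}e^{-c\sqrt{L^i}}<\infty$, the difference is at most $C'_L\|\bV_0\|+o(1)$ for all $n$ with $\ell_n\ge1$. It tends to zero for fixed $n$.

So $U_n$ stays small, and the bounds $O(2^{-n})$ hold on the torus too. When $1\le\ell_n<L$, the kernel of $G_{\zeta_n}$ is bounded by a constant depending on $L$, and we integrate it in one last application of Lemma \ref{tree}$(a)$. The denominator is thus a product of non-zero factors, and $W_S$ is the sum of all the constants produced. For fixed $n$ these converge to $c_{S,n}$ by Lemma \ref{tree}$(b)$.
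\end{proof}

From now on correlations are understood in this limit.

\subsection{The scaling limit}
Consider the functionals anchored at one point whose monomials all have charge $\equiv\pm2\pmod k$. We identify different anchors by translation. On this space $T_0\Psi^\pm=L^{-1}\Psi^\pm$. By Lemma \ref{power}$(b)$, $T_0$ has norm at most $CL^{-2}$ on the quotient by their span.

Hence $T_*:=T_{\bV_*(\lambda)}$ has two eigenvalues near $L^{-1}$, and the rest of its spectrum has modulus less than $1/(2L)$. It commutes with the phase changes, so it has eigenvectors $\Psi_*^\pm=\Psi^\pm+O(\lambda)$ that transform under them as $\Psi^\pm$ do. The exchange $\psi^+\leftrightarrow\psi^-$ preserves odd covariances, $Q_D$ and $I$. It therefore fixes $\bV_*(\lambda)$, and the two eigenvalues coincide. We denote them by
\[
\mu=L^{-\kappa_*(\lambda)},
\]
where $\kappa_*$ is analytic and $\kappa_*(0)=1$.

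Now suppose that each $B_{\{i\}}$ is in this space and is the translate, by the second symmetry in \eqref{sym}, of a fixed functional. For $\bV_0\in\cX_0$ we allow all translations. Let $\lambda=\lambda_\infty$. The powers of $T_*/\mu$ converge, and $T_{\bV_n}-T_*=O(2^{-n})$. By variation of constants,
\begin{equation}\label{amp}
\mu^{-n}B_{\{i\},n}=\sum_{\sigma=\pm}a_i^\sigma\,\Psi_*^\sigma(x_i/L^n)+o(1),\qquad n\to\infty.
\end{equation}
The {\it amplitudes} $a_i^\sigma$ are analytic in the data. They do not depend on $x_i$, because $K_1+K_2=0$.

\begin{prop}\label{scaling}
There are functions $F_\lambda(y;\sigma)$ of distinct points $y_1,\dots,y_r$ and signs $\sigma_1,\dots,\sigma_r$, analytic in $\lambda$ and zero unless $\sum\sigma_i=0$, with the following property. Take systems as above with $x_i=L^ny_i$, in which all $\|B_S\|$ are bounded independently of the points. Then
\[
\mu^{-nr}\cdot(\text{\rm correlation})=\sum_\sigma\prod_ia_i^{\sigma_i}\,F_{\lambda}(y;\sigma)+o(1),\qquad n\to\infty.
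\]
This is uniform for $y$ in compact sets of distinct points, and uniform in the data.
\end{prop}

\begin{proof}
It suffices to treat the truncated correlations. Let a tilde denote multiplication of $B_{S,m}$ or $c_{S,m}$ by $\mu^{-m|S|}$. At step $m\le n$ the anchors are at mutual distances of order $L^{n-m}$. By \eqref{amp} the $\tilde B_{\{i\},m}$ are bounded. For $|S|\ge2$, \eqref{rec} and Lemma \ref{power}$(b)$ give, by induction on $|S|$,
\[
\|\tilde B_{S,m+1}\|+|\tilde c_{S,m+1}|\le Ce^{-c\sqrt{L^{n-m}}}\big(\|\tilde B_{S,m}\|+1\big),\qquad m<n.
\]
The factor in front is below $1/2$ for all but boundedly many $m$. So the left hand side is $O(e^{-c\sqrt{L^{n-m}}})$. The weight in the norm gives the same bound for $c_{S,0}$.

Fix $J$ and stop at the step $m=n-J$. The constants produced so far, and the $B_{S',m}$ with $|S'|\ge2$, contribute $O(C^Je^{-c\sqrt{L^J}})$ to $\mu^{-n|S|}W_S$. By Lemma \ref{volume}, the rest depends continuously on $\bV_m$ and the $\tilde B_{\{i\},m}$. Proposition \ref{fixed} and \eqref{amp} then give
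\[
\mu^{-n|S|}W_S=\sum_\sigma\prod_{i\in S}a_i^{\sigma_i}\cdot\mu^{-J|S|}W^*_S(L^Jy;\sigma)+o(1)+O\big(C^Je^{-c\sqrt{L^J}}\big).
\]
Here $W_S^*$ belongs to the system with state $\bV_*(\lambda)$, with $B_{\{i\}}=\Psi_*^{\sigma_i}$, and with all other $B_S$ zero. Applied to that system itself, this formula shows that $\mu^{-J|S|}W_S^*(L^Jy;\sigma)$ is a Cauchy sequence in $J$, uniformly in $\lambda$. Its limit is analytic in $\lambda$, and by the phase symmetry it vanishes unless the signs sum to zero.
\end{proof}

\section{The correlations at a fixed point}\label{lutsec}

\begin{prop}\label{formula}
We have $\kappa_*'(0)=1/(2\pi)$. There is an analytic function $f$ with $f(0)\ne0$ such that, whenever $\sum\sigma_i=0$,
\begin{equation}\label{F}
F_\lambda(y;\sigma)=f(\lambda)^{r/2}\prod_{i<j}|y_i-y_j|^{2\kappa_*(\lambda)\sigma_i\sigma_j}.
\end{equation}
\end{prop}

For the Thirring model a formula of this kind is proved in \cite{BFM}. Since both sides of \eqref{F} are analytic, we only need it to all orders in $\lambda$. For this the classical solution of the Luttinger model \cite{Sch,ML} suffices, at the level of formal power series.

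\begin{proof}
On a torus of size $\ell$ with antiperiodic boundary conditions, take the covariance $1/D$ with no cutoff, and the interaction
\[
u\iint v(x-x')\,\psi^+_1\psi_1^-(x)\,\psi_2^+\psi_2^-(x'),\qquad\hat v(p)=\chi(p/12).
\]
The kernels of $1/D$ are odd. In the plane they are $i/(2\pi x)$ and $i/(2\pi\bar x)$, with $x$ regarded as a complex number.

Define the correlation of the $\psi_1^{\sigma_i}\psi_2^{\sigma_i}(x_i)$ as a formal series in $u$, by the Feynman rules. Each graph consists of chains and loops of propagators, joined by $v$-lines. The propagators are locally in $L^{3/2}$, so the chains and the loops of length at least three converge absolutely. Loops of length one are set to zero, and loops of length two are principal values.

\smallskip
{\it Step 1: to each order this is a system.} Write $1/D=G_0+(1-\chi)/D$. As $\chi$ is radial, the kernel of the second term is that of $1/D$ times the integral of the kernel of $\chi$ outside the disc of radius $|x|$. So it is $O(|x|^{-1}e^{-c|x|^{2/3}})$. Sum the connected graphs built from this term and smooth their external fields. This gives formal series for a bulk functional, and for functionals $B_S$.

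Each coefficient has finite norm, uniformly for $|x_i-x_j|\ge1$. Indeed, first merge each loop of length two with its two $v$-lines into one smooth, rapidly decaying line, and distribute the weight over the lines. The other loops and the chains are then integrable once one of their vertices is fixed, and chains joining two anchors are bounded. Integrate along a spanning forest of $v$-lines, rooted at the anchors or at the pinned field, and bound the other $v$-lines by their suprema. Separating long and short terms as in Lemma \ref{tree}$(b)$ shows that the coefficients on the torus differ from the periodized ones by $O(e^{-c\sqrt\ell})$.

The bulk functional is $uI+O(u^2)$, and it has the symmetries that define $\cX_0$. Truncate all the series at order $u^M$, and normalize. For small complex $u$ we obtain a system, whose correlation agrees with the formal one to order $u^M$. Its limiting parameter is $\lambda(u)=u+O(u^2)$, by Proposition \ref{fixed}. Only the amplitudes $a_i^{\sigma_i}=1+O(u)$ are non-zero, and they depend only on $\sigma_i$.

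\smallskip
{\it Step 2: summing the formal series.} The interaction arises by averaging $\exp\sum_j\int\cA_j\psi_j^+\psi_j^-$ over formal Gaussian fields whose only covariance is $\langle\cA_1(x)\cA_2(x')\rangle=uv(x-x')$. On the torus these fields are trigonometric polynomials. Write $\cA_j=\cA_j^0+D_j(-i\nabla)\eta_j$, with $\cA_j^0$ constant and $\eta_j$ of mean zero. For fixed $\cA$ the chains sum to
\begin{equation}\label{gauge}
(D+\cA)^{-1}(x,x')=e^{-\eta(x)+\eta(x')}(D+\cA^0)^{-1}(x,x').
\end{equation}

The variation with respect to $\cA(x')$ of the sum of the loops is the limit of $(D+\cA)^{-1}(x,x')-D^{-1}(x,x')$, averaged over small circles $|x-x'|=\text{const}$. For the loop of length two this agrees with the principal value, because the discrepancy is proportional to $(\bar x-\bar x')/(x-x')$ or its conjugate, which averages to zero. By \eqref{gauge}, for the first species this limit is $-\frac i{2\pi}\,\partial\eta_1/\partial x'$ plus a function of $\cA_1^0$, the derivative being the complex one. The second species is similar. Hence the loops sum to a function of $\cA^0$ plus
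\[
-\frac1{8\pi}\sum_j\int\nabla\eta_j\cdot\nabla\eta_j .
\]

The constant modes are independent of $\eta$, and they drop out as $\ell\to\infty$. Indeed, by scaling, the covariance of $\ell\cA^0$ and its loop weight do not depend on $\ell$. Moreover $(D+\cA^0)^{-1}(x,x')$ tends to the propagator of the plane, coefficientwise in $\ell\cA^0$.

By \eqref{gauge}, the field $\eta$ contributes the factor $\exp(-\sum_i\sigma_i(\eta_1+\eta_2)(x_i))$. The covariance of $\eta_1+\eta_2$ has symbol $-2u\hat v/|p|^2$, and the loops change it to $-8\pi u\hat v/((4\pi-u\hat v)|p|^2)$. The free correlation is a product of two Cauchy determinants. So for $\sum\sigma_i=0$ the formal correlation tends to
\[
(2\pi)^{-r}\prod_{i<j}|x_i-x_j|^{2\sigma_i\sigma_j}\,
\exp\Big(-\int\frac{4\pi u\hat v}{4\pi-u\hat v}\,\Big|\sum_i\sigma_ie^{ip\cdot x_i}\Big|^2\frac{d^2p}{(2\pi)^2|p|^2}\Big).
\]
Since $\hat v=1$ near $0$, this equals
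\begin{equation}\label{lutt}
C(u)^r\prod_{i<j}|x_i-x_j|^{2\kappa_u\sigma_i\sigma_j},\qquad\kappa_u=\frac{4\pi+u}{4\pi-u},
\end{equation}
up to a relative error whose coefficients decay faster than any power of the smallest distance. Here $C(0)=1/(2\pi)$.

\smallskip
{\it Step 3: comparison.} Put $x_i=L^ny_i$ and apply Proposition \ref{scaling} to the system of Step 1. The convergence is uniform for $u$ in a disc, so the Taylor coefficients converge. By \eqref{lutt}, the coefficients up to order $M$ of $(\mu L^{\kappa_u})^{-nr}$ must then converge as $n\to\infty$. This forces $\kappa_*(\lambda(u))\equiv\kappa_u\pmod{u^{M+1}}$, and in particular $\kappa_*'(0)=1/(2\pi)$.

It follows that $F_{\lambda(u)}(y;\sigma)$ agrees, to order $u^M$, with the product in \eqref{F} times the $(r/2)$th power of a series that does not depend on $r$, $y$ or $\sigma$. Let $f(\lambda)$ be the value of $F_\lambda$ for two fixed points at distance one. Then \eqref{F} holds to order $\lambda^M$. As $M$ is arbitrary, it holds identically.
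\end{proof}

\section{Proof of Theorem \ref{main}}

We first turn \eqref{weight} into a system. With the notation \eqref{zeros}, split the covariance $1/\cK$ into a {\it low} part, supported near the $K_j$ and equal at $K_j+p$ to
\[
\frac{\chi(p/\ve)}{c_j\big(D_j(p)+\chi(p/\ve)f_j(p)\big)},
\]
and the remaining {\it high} part. The latter vanishes near the $K_j$ and is of Gevrey class $3/2$. Integrate it against $\exp(z\sum m_H+\sum s_im_{O_i})$, using Lemma \ref{tree} on the lattice. This gives a bulk functional of norm at most $C_\ve|z|$. It also gives functionals $B_S$, anchored at the centers of the holes, whose norms are bounded independently of the positions.

The low part is the covariance of
\begin{equation}\label{subst}
\psi^+(x)=\ve^{1/2}\sum_jc_j^{-1}e^{iK_j\cdot x}\psi_j^+(\ve x),\qquad
\psi^-(x)=\ve^{1/2}\sum_je^{-iK_j\cdot x}\psi_j^-(\ve x)
\end{equation}
under $e^{Q_{f^\ve}}\mu_{G_0}$, where $f^\ve(p)=f(\ve p)/\ve$; this is \eqref{rules}. Make this substitution, add $Q_{f^\ve}$, and smooth. The resulting bulk functional has norm at most $C\ve+C_\ve|z|$.

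It has the three symmetries \eqref{sym}. The first holds because $m_H$ has charge $\pm k$, and the other two come from the translations and rotations of the lattice. For the rotation, note that $e^{iK_j\cdot(\varrho x-x)}$ is constant on the unit triangles of each orientation.

Choose $\ve$ and then $z_0$ so small that the normalization of this functional is a small state for $|z|\le z_0$. For $3\nmid N$ and each $\theta$, the fields live on an admissible torus of size $\ve N$. By Lemma \ref{tree}$(b)$ we have obtained a system, and its data in the plane do not depend on $\theta$.

Lemmas \ref{kast} and \ref{volume} now show that the limit \eqref{defomega} exists and is analytic in $z$. The probability that given disjoint tiles occur is the ratio in \eqref{defomega} times a power of $z$, so the random tilings converge. Given $H$, by \cite[Theorem 1.1]{ec} there is an opposite triangle $H'$ of side $k$ with $\omega_0(H,H')>0$. The probability that $H$ is a mobile hole is at least $z^2\omega_z(H,H')$. This proves $(a)$, after decreasing $z_0$.

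Put $\kappa(z)=\kappa_*(\lambda_\infty(z))$. For $z=0$ all the $V_n$ are quadratic, so $\lambda_\infty(0)=0$ and $\kappa(0)=1$. Let the $O_i$ be triangles of side two, at mutual distances of order $R$. Choose $n$ with $1\le\ve R/L^n<L$. Since $\sum_{i<j}\sigma_i\sigma_j=-r/2$ when the signs sum to zero, Propositions \ref{scaling} and \ref{formula} give
\begin{equation}\label{general}
\omega_z(O_1,\dots,O_r)=\big(f(\lambda_\infty)\ve^{-2\kappa}\big)^{r/2}
\sum_{\sigma_1+\dots+\sigma_r=0}\ \prod_ia_i^{\sigma_i}\prod_{i<j}\di(O_i,O_j)^{2\kappa\sigma_i\sigma_j}+o(|R^{-r\kappa}|).
\end{equation}

The amplitudes depend only on the orientation of the hole. Call them $a_\triangle^\pm$ and $a_\triangledown^\pm$, and put
\[
A(z)^2=f(\lambda_\infty)\,\ve^{-2\kappa}\big(a^+_\triangle a^-_\triangledown+a^-_\triangle a^+_\triangledown\big).
\]
At $z=0$ it is known that $\omega_0(O_1,O_2)\sim\frac3{4\pi^2}\di(O_1,O_2)^{-2}$ for opposite holes \cite{ec,CF}. So $A(0)^2=3/(4\pi^2)$, and $A(z)\ne0$ for small $z$. Now \eqref{two} is the case $r=2$ of \eqref{general}.

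For $z\ge0$ the left hand side of \eqref{two} is non-negative at all distances. Hence $\kappa(z)$ is real and $A(z)^2>0$. Finally, if $k\ge6$ then $2\not\equiv-2\pmod k$. Since charge is conserved modulo $k$, we get $a_\triangle^-=a_\triangledown^+=0$. Only one term of \eqref{general} survives, and it is \eqref{many}. \hfill$\square$

\section{Proof of Theorem \ref{strict}}

Replacing $z$ by $-z$ amounts to the phase change $\psi^\sigma\to e^{i\pi\sigma/k}\psi^\sigma$, so $\lambda_\infty$ is even in $z$. As $\kappa_*'(0)>0$, we must show that the coefficient of $z^2$ in $\lambda_\infty$ is negative.

\subsection{A formula for the coefficient}
At $z=0$ all $\zeta_n$ vanish, and the $V_n$ are quadratic with symbols $O(|p|^2)$. The terms of first order in $z$ have charge $\pm k$. The coefficient of $z^2$ in $\lambda_n$ can therefore be computed by second order perturbation theory, integrating the first $n$ scales at once. By \eqref{subst} it equals
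\[
\frac1{c_1c_2|\Lambda|}\sum_{H'}d_n(H').
\]
Here $H$ is a fixed up-pointing triangle of side $k$, and $H'$ runs over the down-pointing ones. The number $d_n(H')$ is the coefficient of $\xi_1^+\xi_1^-\xi_2^+\xi_2^-$ in $e^{\Delta}(m_Hm_{H'})$, evaluated on the plane waves $\psi^\sigma(x)=\sum_je^{i\sigma K_j\cdot x}\xi_j^\sigma$. The covariance in $\Delta$ is $1/\cK$, cut off smoothly at distance of order $\ve L^{-n}$ from the $K_j$.

The kernel of this covariance has the form $\sum_je^{iK_j\cdot x}g_j(x)$, with $g_j=O(|x|^{-1})$ and $\nabla g_j=O(|x|^{-2})$ uniformly in $n$. It converges pointwise to the coupling function $\cK^{-1}(x)$ of \cite{Ken}.

In every term of $d_n$ at least $k-2$ lines join $H$ to $H'$. The terms with three or more lines are $O(\di(H,H')^{-3})$. If there are only two lines, then both plane waves $\psi^+$ sit in $H$. Each line is, as a function of its end in $H$, a combination of these plane waves up to $O(\di(H,H')^{-2})$. By antisymmetry these terms add up to $O(\di(H,H')^{-4})$.

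We may thus let $n\to\infty$ under the sum, and obtain numbers $d(H')$ formed with $\cK^{-1}$. Since $c_1c_2<0$, it remains to show that all $d(H')$ are non-negative and that one of them is positive.

\subsection{Positivity}
If $H$ and $H'$ overlap, then $d(H')=0$. Otherwise we can delete the vertical lozenges from $m_H$ and $m_{H'}$. Indeed, they are forced one after another, and the plane waves lie in the kernel of the quadratic form, so each deletion is a Gaussian integration by parts.

What remains is a row of up-pointing unit triangles $x+ae$ and a row of down-pointing ones $x'+be$, where $0\le a,b<k$ and $e$ is the horizontal unit vector. Up to a sign independent of the positions,
\begin{equation}\label{border}
d(H')=\det\begin{pmatrix}P&U\\U'&0\end{pmatrix},\quad
P_{ab}=\cK^{-1}(x-x'+(a-b)e),\quad U_{aj}=e^{iK_j\cdot(x+ae)},\quad U'_{jb}=e^{-iK_j\cdot(x'+be)}.
\end{equation}
With the same sign, $\det P=\omega_0(H,H')$.

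Let $\Theta F(x)=F(x-e)+F(x)+F(x+e)$. This operator annihilates both plane waves. Row and column operations therefore show that $d(H')$ is a non-zero constant, independent of $x$ and $x'$, times
\[
\mathcal D(x-x')=\det\big((\Theta^2\cK^{-1})(x-x'+(a-b)e)\big)_{0\le a,b<k-2}.
\]

Now consider four other holes. The first is a row of $k+2$ down-pointing unit triangles starting at $x'$. The second is a row of $k-2$ up-pointing ones starting at $x+2e$. The last two are pairs of consecutive up-pointing ones, starting at $x+t_1e$ and $x+t_2e$. All four are unions of chords. By Lemma \ref{kast} at $z=0$, the corresponding determinant of order $k+2$ in $\cK^{-1}$ has a weak sign that does not depend on the positions.

From \eqref{zeros} we have, as $t\to\infty$,
\[
\cK^{-1}(x+te)=\sum_j\frac{p_j}{t}e^{iK_j\cdot(x+te)}+O(t^{-2}),\qquad
\Theta\cK^{-1}(x+te)=\sum_j\frac{p'_j}{t^2}e^{iK_j\cdot(x+te)}+O(t^{-3}),
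\]
with non-zero constants $p_j$, $p_j'$. Multiply the determinant by $t_1^2$ and let $t_1\to\infty$. Then multiply by $t_2^4$ and let $t_2\to\infty$. Each limit replaces two rows by plane waves, and eliminating these applies $\Theta$ to the columns. The result is a fixed non-zero multiple of $\mathcal D(x-x')$. Hence all the numbers $d(H')$ lie on one closed ray from the origin.

Finally, let $H$ and $H'$ share their horizontal side. Then
\[
P_{ab}=\frac1{2\pi}\int_{2\pi/3}^{4\pi/3}e^{i(a-b)\vartheta}\,d\vartheta
\]
is positive definite, so the sign in \eqref{border} is $+$. The rows of $U'$ are those of $U^*$ times two phases whose product is $1$. Thus $d(H')=\det P\cdot\det(U^*P^{-1}U)>0$. The ray is the positive real axis, and the proof is complete. \hfill$\square$

\section{Concluding remarks}

We have shown that the electrostatic law for holes is stable under the addition of a dilute gas of holes of even side at least four. The gas acts as a dielectric: it strictly lowers the exponent, and for $k\ge6$ it leaves the superposition principle intact.

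Several cases are not covered. Holes of odd side are not given by local Grassmann monomials, so our method does not reach odd $k$, and in particular the predicted first case $k=3$. For $k=2$ the mobile holes produce a quadratic term that grows under $R$. This is how screening should appear, but we have not proved it. We expect \eqref{many} to hold, with the same $\kappa(z)$ and suitable constants, for all test holes whose charges are less than $k/2$ in absolute value. It would also be interesting to know how far in $z$ the dielectric phase extends.

\end{document}
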